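\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coroll}{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sel}{\operatorname{sel}}

\title[Mixing time of branching-selection systems]{The mixing time of a branching-selection particle system on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast the Brunet-Derrida system of $N$ particles, with binary branching and Gaussian steps, forgets its initial condition. We prove that the population, viewed up to translation, has a total variation mixing time of order $(\log N)^2\log\log N$, and that its exponential rate of convergence to equilibrium is asymptotic to $3\pi^2\log 2\,(\log N)^{-2}$. The joint law of all $N$ particles thus reaches equilibrium long before the time $(\log N)^3$ associated with the genealogy and with the fluctuations of the front. The proof combines a monotonicity property of the gaps between particles, a comparison with the heat equation in an interval, and a unique continuation argument showing that the noise of the leading particles erases the memory of all the others.
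\end{abstract}

\maketitle

\section{Introduction}

\subsection{Time scales of Brunet-Derrida fronts}

In a branching-selection system, a population of $N$ particles on the line repeatedly reproduces and is cut back to its $N$ rightmost members. B\'erard and Gou\'er\'e~\cite{BG} proved the prediction of Brunet and Derrida~\cite{BD} that the speed $v_N$ of such a population falls short of its limit by an amount of order $(\log N)^{-2}$. Their proof follows the system for $(\log N)^3$ generations, and their paper closes by asking what part this time scale plays in the dynamics.

According to Brunet, Derrida, Mueller and Munier~\cite{BDMM1,BDMM2}, it is the time over which the position of the front fluctuates and ancestral lines coalesce. Maillard~\cite{Mai} proved the first statement for branching Brownian motion with selection, started from suitable initial conditions. Berestycki, Berestycki and Schweinsberg~\cite{BBS} proved the second for branching Brownian motion with absorption, and Berestycki and Zhao~\cite{BZ} obtained a genealogical lower bound of order $(\log N)^3$ for the model with selection.

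A third basic quantity is the time the population needs to reach equilibrium. Convergence for fixed $N$ is known for continuous-time versions of the model, see Durrett and Remenik~\cite{DR}. Berestycki and Tough~\cite{BT} identified the large $N$ limit of the equilibrium profile in the Brownian case. We know of no bound on the mixing time of these systems that is polynomial in $\log N$.

Two arguments point to $(\log N)^3$ as the answer. First, this is how long the population takes to descend from a single ancestor. Second, for the F-KPP equation with a cutoff at $1/N$, physicists found that the profile relaxes at a rate of order $(\log N)^{-2}$~\cite{KNS,PvS}. Total variation detects changes of relative size $N^{-1/2}$ in the profile, and at this rate a perturbation needs a time of order $(\log N)^3$ to become that small. We show that the predicted rate is correct for the particle system, but that mixing is nevertheless much faster.

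\subsection{Main results}

We consider the model of~\cite{BG} with Gaussian steps. In each generation:
\begin{itemize}
\item every particle gives way to two children, displaced from it by independent standard Gaussian variables;
\item the $N$ leftmost of these $2N$ children are discarded.
\end{itemize}
Let $X_n=(X_n(1)\le\dots\le X_n(N))$ be the population at time $n$. Its shape is the vector of gaps $\Gamma(X_n)=(X_n(j+1)-X_n(j))_{1\le j<N}$, which is a Markov chain. Set
$$d_N(n):=\sup_{x,x'}\big\|\P_x(\Gamma(X_n)\in\cdot)-\P_{x'}(\Gamma(X_n)\in\cdot)\big\|_{TV},$$
the supremum being over all pairs of initial populations. This sequence is non-increasing and submultiplicative. When it tends to $0$, the chain has a unique invariant law, and the worst-case distance to that law lies between $d_N(n)/2$ and $d_N(n)$.

\begin{theorem}\label{t:mix}
There are constants $0<c<C<\infty$ such that, as $N\to\infty$,
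$$d_N\big(\lfloor c(\log N)^2\log\log N\rfloor\big)\to1,\qquad d_N\big(\lfloor C(\log N)^2\log\log N\rfloor\big)\to0 .$$
\end{theorem}

The second result identifies the relaxation rate $\lambda_N:=-\lim_n n^{-1}\log d_N(n)$. Equivalently, $e^{-\lambda_N}$ is the spectral radius of the transition operator on bounded functions of the shape, modulo constants.

\begin{theorem}\label{t:gap}
As $N\to\infty$, $\ \lambda_N\sim 3\pi^2\log 2\,(\log N)^{-2}$.
\end{theorem}

For our steps, the theorem of~\cite{BG} reads $v_\infty-v_N\sim\frac{\pi^2}{2}t^*(\log N)^{-2}$ with $t^*=\sqrt{2\log2}$. Hence $\lambda_N\sim3t^*(v_\infty-v_N)$.

\subsection{Credits}

From~\cite{BG} we use the monotone coupling, a bound on the diameter, and the idea of comparing the system with killed branching random walks. Exponential weights with a sine profile in a strip of width $\log N$ are the main tool of~\cite{BBS,Mai}. Theorem~\ref{t:gap} is the counterpart for particles of the slowest relaxation rate computed for the cutoff equation in~\cite{PvS}. The monotonicity of Section~\ref{s:elem} is an instance of total positivity~\cite{Kar}. Related comparisons appear in~\cite{Sar} for the gaps of competing Brownian particles, and in~\cite{BT} for a free boundary problem.

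Section~\ref{s:upper} borrows three ideas from other subjects. That noise in a few directions can regularize a large system, by way of a control problem, is the principle used by Hairer and Mattingly~\cite{HM}. Alternating observation and dissipation for the heat equation goes back to Lebeau and Robbiano~\cite{LR}. The power series in Lemma~\ref{l:uc} is classical, and is used for control purposes in~\cite{MRR}.

\subsection{Organization of the paper}

Section~\ref{s:not} sets up the notation. Section~\ref{s:elem} reduces contraction of the gaps to a question about ancestors, and Section~\ref{s:brw} compares the population with the heat equation. Theorem~\ref{t:gap} is proved in Section~\ref{s:rate}. The two halves of Theorem~\ref{t:mix} are proved in Sections~\ref{s:lower} and~\ref{s:upper}. Section~\ref{s:disc} is informal.

\section{Notations and definitions}\label{s:not}

\subsection{Populations}

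We multiply all positions by $t^*$ and subtract a linear function of time, which does not affect $d_N$. The steps become copies of a Gaussian variable $\xi$ with mean $-\sigma^2$ and variance $\sigma^2:=2\log2$. We call its density $p$. If $\zeta$ is a centered Gaussian variable with variance $\sigma^2$, then
\begin{equation}\label{e:tilt}
2\,\E[e^{\xi}\phi(\xi)]=\E[\phi(\zeta)].
\end{equation}
We write $\TT\phi(y):=\E\phi(y+\zeta)$, and $(S_t)_{t\ge0}$ for Brownian motion with variance $\sigma^2$ per unit time.

Functions of a population are identified with symmetric functions on $\R^N$, and $P$ is the transition kernel of $(X_n)$. We denote by $\Pi_n\in\R^{2N}$ the increasing list of the children of $X_{n-1}$. Thus $X_n=\sel(\Pi_n)$, where $\sel$ retains the $N$ largest coordinates. The $\sigma$-field $\U$ generated by $(\Pi_n)_{n\ge1}$ records all positions, but no parentage.

For $f\in\R^N$, let $\osc f:=\max f-\min f$. For $1\le J<N$, let $e_J$ be the indicator vector of $\{J+1,\dots,N\}$.

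\subsection{Scales and weights}

A numerical constant $K_0$ will be specified in Section~\ref{s:upper}. We set
$$L:=\log N,\quad \tau:=\lceil L^2\rceil,\quad \beta:=\frac{\pi^2\sigma^2}{2}=\pi^2\log2,\quad h:=(20+4\beta K_0)\log L .$$
Constants $c,C$ may change from line to line and may depend on $K_0$. Throughout, $N$ is large. Terms $o(1)$ are uniform over the initial conditions under consideration, and w.h.p.\ means with probability $1-o(1)$.

A particle at $y$ has weight $e^y$, and $Z(x):=\sum_ie^{x_i}$. We call $x$ \emph{normalized} if $Z(x)=1$, and write $\hat x$ for the normalized translate of $x$. Let $\varphi_k(y):=\sin(-k\pi y/L)\un(-L<y<0)$. The semigroup of $S$ killed outside $(-L,0)$ is
\begin{equation}\label{e:heat}
H_t\phi=\frac2L\sum_{k\ge1}e^{-\beta k^2t/L^2}\Big(\int\varphi_k\phi\Big)\varphi_k,\qquad\text{and}\qquad|\varphi_k|\le k\varphi_1 .
\end{equation}
For $t\ge L^2$, its kernel is therefore at least half of its first term. The same holds in any interval, after rescaling. Finally, let
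$$a_k(x,f):=\sum_if(i)e^{\hat x_i}\varphi_k(\hat x_i),\qquad a_k(x):=a_k(x,\un).$$
We say that $x$ is \emph{spread} if $a_1(x)\ge L^{-1/10}$.

\section{Elementary properties of the model}\label{s:elem}

\subsection{Coupling and diameter}

The next lemma follows from translation invariance and from Lemma 1 and Proposition 1 of~\cite{BG}. The first of these couples two systems by giving the same steps to particles of the same rank. The second dominates the diameter at time $n_0:=\lceil\log_2N\rceil+1$ by $n_0$ times the range of $2Nn_0$ independent steps.

\begin{lemma}\label{l:BG}
(a) Systems started from $x$ and $x'$ can be coupled so that any coordinatewise inequality $x\le x'+b$ or $x'\le x+b$, with $b\in\R$, passes to $(\Pi_n,\Pi_n')$ and to $(X_n,X_n')$ for all $n$.

(b) $\sup_x\E_x\diam X_{n_0}\le CL^{3/2}$.
\end{lemma}

\subsection{Ancestry given the positions}

Let $\rho_n(j)$ be the rank in $X_{n-1}$ of the parent of $\Pi_n(j)$. Given $\U$, the maps $\rho_n$ are independent. The conditional probability that $\rho_n$ equals a given two-to-one map $\rho$ is proportional to
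\begin{equation}\label{e:parent}
\prod_{j=1}^{2N}p\big(\Pi_n(j)-X_{n-1}(\rho(j))\big).
\end{equation}
For $f\in\R^N$, put $f_0:=f$ and
$$\tilde f_n(j):=\E[f_{n-1}(\rho_n(j))\mid\U]\quad(j\le2N),\qquad f_n(j):=\tilde f_n(N+j)\quad(j\le N).$$
Thus $f_n(j)$ is the conditional mean of the value of $f$ at the initial ancestor of $X_n(j)$. The map $f\mapsto f_n$ is a stochastic matrix determined by $X_0,\Pi_1,\dots,\Pi_n$.

\begin{lemma}\label{l:mono}
If $f$ is non-decreasing, so are $\tilde f_n$ and $f_n$.
\end{lemma}

\begin{proof}
It suffices to take $n=1$ and $f=e_J$. Exchanging the values at $j$ and $j+1$ is a bijection from the maps with $\rho(j)>J\ge\rho(j+1)$ to those with $\rho(j+1)>J\ge\rho(j)$. It does not decrease~\eqref{e:parent}, because $\log p$ is concave. Hence $\tilde f_1(j+1)\ge\tilde f_1(j)$.
\end{proof}

Define
$$q(n):=\sup_{x,J}\E_x\osc (e_J)_n .$$
A non-decreasing $f$ is a constant plus a non-negative combination of the $e_J$, of total mass $\osc f$. So $\E_x\osc f_n\le q(n)\osc f$. By Lemma~\ref{l:mono} and the Markov property, $q$ is non-increasing and submultiplicative.

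\subsection{Contraction of the gaps}

\begin{prop}\label{p:contr}
(a) For every Lipschitz function $F$ of the population and every $n\ge1$,
$\ \nabla P^nF(x)\cdot f=\E_x[\nabla F(X_n)\cdot f_n]$.

(b) Any two systems can be coupled so that
$$\E\|\Gamma(X_{n_0+n})-\Gamma(X'_{n_0+n})\|_1\le CL^{3/2}q(n).$$

(c) $d_N(n_0+n+1)\le CNL^{3/2}q(n)$.
\end{prop}

\begin{proof}
The function $PF$ is the Gaussian average of the Lipschitz function $F\circ\sel$, so it is smooth and Lipschitz. Differentiating under the expectation moves each child by the value of $f$ at its parent. Conditioning on $\U$ gives (a) for $n=1$, and we iterate.

Let $F$ be a function of the gaps, $1$-Lipschitz for the $\ell^1$ norm. Then $|\nabla F\cdot f|\le\osc f$ for non-decreasing $f$. The derivative in the $J$-th gap is the derivative along $e_J$, so $P^nF$ is $q(n)$-Lipschitz by (a). Since $\|\Gamma(x)\|_1=\diam x$, Lemma~\ref{l:BG}(b) gives
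$$|P^{n_0+n}F(x)-P^{n_0+n}F(x')|\le CL^{3/2}q(n).$$
Kantorovich duality yields (b). For (c), if $0\le F\le1$ then $|\partial_iPF|\le2\|p'\|_1$, so $PF$ is $CN$-Lipschitz in the gaps.
\end{proof}

\section{Results on the branching random walk killed outside a strip}\label{s:brw}

In this section $X_0=x$ is normalized. We realize the system inside $N$ independent branching random walks. By~\eqref{e:tilt}, the expected total weight of the vertices of generation $n$ whose ancestral path satisfies a given condition is
$$\sum_ie^{x_i}\,\P_{x_i}\big((S_m)_{m=0,\dots,n}\text{ satisfies the condition}\big).$$
We refer to this as the many-to-one formula.

\subsection{The heat equation}

Let $\Omega_0:=\{\sup_nZ(\Pi_n)\le e^h\}\in\U$ and $I:=(-L+h,-h)$. Let $\K_n$ be the set of vertices of generation $n$ whose whole ancestral path lies in $I$. We denote by $Y_u$ the position of a vertex $u$.

\begin{lemma}\label{l:killed}
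We have $\P(\Omega_0)\ge1-e^{-h}$, and on $\Omega_0$ all the vertices of $\K_n$ belong to $X_n$. If $|\phi|\le1$, the sum of $e^{Y_u}\phi(Y_u)$ over the $u\in\K_n$ descending from a given set of initial particles has variance at most $ne^{-h}$. All this remains true if some initial particles are at $-\infty$.
\end{lemma}

\begin{proof}
The sequence $Z(\Pi_n)$ is a non-negative supermartingale with mean at most $1$, which gives the first claim. If a child located above $-L+h$ is discarded at time $n$, then $Z(\Pi_n)>Ne^{-L+h}=e^h$. This gives the second.

The conditional mean of the sum given generation $m$ is a sum over the children of $\K_{m-1}$. Given generation $m-1$, its terms are independent and bounded by $e^{-h}$. The sum of their absolute values has expectation at most $1$. So each of the $n$ martingale increments has variance at most $e^{-h}$.
\end{proof}

Put $\mu_n^f(\phi):=\sum_jf_n(j)e^{X_n(j)}\phi(X_n(j))$, and $\mu_n:=\mu_n^{\un}$.

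\begin{prop}\label{p:heat}
If $f\in\{0,1\}^N$, $|\phi|\le1$ and $1\le n\le L^3$, then
$$\E\big[\,|\mu^f_n(\phi)-\mu_0^f(H_n\phi)|\,;\Omega_0\big]\le Ch/\sqrt n .$$
\end{prop}

\begin{proof}
By Jensen's inequality given $\U$, we may replace $\mu_n^f(\phi)$ by the sum of $e^{Y_u}\phi(Y_u)$ over the actual descendants in $X_n$ of the set $\{f=1\}$.

Let $E^-$ and $E^+$ be the events that $S_0,S_1,\dots,S_n$ all lie in $I$, respectively in $[-L-h,h]$. Let $E^0$ be the event that $S$ stays in $(-L,0)$ during $[0,n]$. Except with probability $Cne^{-ch^2}$, the oscillation of $S$ on each interval $[m,m+1]\subset[0,n]$ is less than $h$. In that case $E^-\subset E^0\subset E^+$, and $E^+\setminus E^-$ forces
$$\max_{[0,n]}S\in[-h,2h]\qquad\text{or}\qquad\min_{[0,n]}S\in[-L-2h,-L+h].$$
This has probability at most $Ch/\sqrt n$, whatever the starting point. Hence the contribution of $\K_n$ has mean within $Ch/\sqrt n$ of $\mu_0^f(H_n\phi)$. Its fluctuations are bounded by Lemma~\ref{l:killed}.

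On $\Omega_0$ no particle exceeds $h$. A particle of $X_n$ outside $\K_n$ therefore has its path in $E^+\setminus E^-$, or has an ancestor below $-L-h$. The first kind has expected weight at most $Ch/\sqrt n$. At any time, the particles of the system below $-L-h$ weigh at most $Ne^{-L-h}=e^{-h}$ in total. So the second kind has expected weight at most $(n+1)e^{-h}$.
\end{proof}

\begin{coroll}\label{c:modes}
Let $f\in\{0,1\}^N$, $k\in\{1,2\}$ and $L^2\le n\le L^3$. Then w.h.p.
$$Z(X_n)\,a_k(X_n,f_n)=e^{-\beta k^2n/L^2}a_k(x,f)+O(L^{-9/10}).$$
\end{coroll}

\begin{proof}
By Proposition~\ref{p:heat} and Markov's inequality, this holds for $\mu_n^f(\varphi_k)$. The left-hand side is $\mu_n^f(\varphi_k(\cdot-\log Z(X_n)))$. The two differ by at most $CZ(X_n)|\log Z(X_n)|/L$, and $Z(X_n)\le\log L$ w.h.p.
\end{proof}

\subsection{Reaching a spread population}

We use the following observation twice. If $X_n$ has at least $k\ge1$ particles in $[y,\infty)$, then the number of children in $[y-t,\infty)$ dominates a binomial variable with parameters $2k$ and $\P(\xi\ge-t)$. Therefore
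\begin{equation}\label{e:double}
\Pi_{n+1}\text{ has at least }3k/2\text{ points in }[y-t,\infty),
\end{equation}
except with probability $4\P(\xi<-t)$ (Markov's inequality), or $e^{-ck}$ when $t=4$ (Hoeffding's inequality). In that case $X_{n+1}$ has at least $\min(N,3k/2)$ particles there.

\begin{lemma}\label{l:burn}
From any initial population, w.h.p.\ $X_n$ is spread for some $n\le\tau$.
\end{lemma}

\begin{proof}
Let $s:=\lceil L^{19/10}\rceil$ and $m:=\lceil\log^3L\rceil$. By the reflection principle, $H_s\un\le CL\varphi_1/\sqrt s$. If $x$ is not spread, Proposition~\ref{p:heat} then gives $\E[Z(X_s);\Omega_0]\le CL^{-1/20}$, so that $\P(Z(X_s)>1/e)\le CL^{-1/20}$. Hence w.h.p.\ either one of $X_0,X_s,\dots,X_{(m-1)s}$ is spread, or $Z(X_{ms})\le e^{-m}$. It remains to show that $Z(X_{ms})\ge e^{-Ch^2}$ w.h.p.

Since $\sum_{k\le N}1/k\le1+L$, there is a $k$ such that $k$ particles of $x$ have weight at least $1/(k(1+L))$ each. Apply~\eqref{e:double} with $t=h$ during $\lceil10h\rceil$ generations. W.h.p.\ we then have at least $\min(N,e^{4h}k)$ particles above $y:=-\log k-Ch^2$.

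By Lemma~\ref{l:BG}(a), we may replace this population by one with $k':=\lfloor\min(Ne^{-2h},e^{3h}k)\rfloor$ particles at $y$ and the others at $-\infty$. Its weight is at least $e^{-Ch^2}$. After normalization, the $k'$ particles sit at $-\log k'\in[-L+2h,-2h]$. From there, $S$ stays in $I$ for a time $L^2$ with probability at least $c/L$. By Lemma~\ref{l:killed} and Chebyshev's inequality, w.h.p.\ a fraction $L^{-2}$ of the weight is still present at time $ms$.
\end{proof}

\subsection{Typical configurations}

Let $\T$ be the set of $\Pi\in[-\infty,\infty)^{2N}$ such that:
\begin{itemize}
\item[(T1)] $Z(\Pi)\le e^h$;
\item[(T2)] for each integer $k\in[-L+2h,-2h]$, at least $e^{-k-h}$ points lie in $[k,k+1]$;
\item[(T3)] at least $3N/2$ points lie in $[-L-33h,\infty)$.
\end{itemize}

\begin{lemma}\label{l:typ}
If $x$ is normalized and spread, then w.h.p.\ $\Pi_n\in\T$ for all $n$ with $2\tau\le n\le K_0L^2\log L$.
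\end{lemma}

\begin{proof}
Property (T1) holds on $\Omega_0$. The first Dirichlet eigenfunction of $I$, extended by zero, is within $Ch/L$ of $\varphi_1$. By the remark following~\eqref{e:heat}, for $\tau\le n\le K_0L^2\log L$ and $k$ as in (T2), the weight of $\K_n$ in $[k,k+1]$ has mean at least $2L^{-3-2\beta K_0}$. By Lemma~\ref{l:killed}, it is less than half of this bound with probability at most $L^{-11}$. A union bound shows that w.h.p.\ $X_n$ satisfies (T2) for all these $n$.

In particular $X_n$ then has at least $e^{L-3h-1}$ particles above $-L$. Apply~\eqref{e:double} with $t=4$ during $\lceil8h\rceil+1$ generations. This gives (T3), with a failure probability at most $e^{-\sqrt N}$ for each $n$.
\end{proof}

\section{The relaxation rate}\label{s:rate}

For spread $x$, define
$$\Psi(x,f):=\frac{a_1(x)a_2(x,f)-a_2(x)a_1(x,f)}{a_1(x)^2}.$$
This is the covariance of $f(i)$ and $2\cos(\pi\hat x_i/L)$, when $i$ is drawn with probability proportional to $e^{\hat x_i}\varphi_1(\hat x_i)$. So $\Psi$ is linear in $f$, vanishes on constants, and satisfies $0\le\Psi(x,e_J)\le1$. We write $n_K:=K\tau+1$.

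\begin{prop}\label{p:osc}
There is a constant $D\ge1$ such that, for each fixed integer $K\ge3$, uniformly over spread $x$ and $f=e_J$,
$$\E_x\osc f_{n_K}\le D\big(\Psi(x,f)e^{-3\beta K}+e^{-8\beta K}\big)+o(1).$$
\end{prop}

\begin{proof}
Normalize $x$ and put $\theta:=a_1(x,f)/a_1(x)\in[0,1]$. Let $\phi\ge0$ and $t=m/L^2\ge2$. In~\eqref{e:heat} we have $|\int\varphi_k\phi|\le k\int\varphi_1\phi$, and $|a_k(x,f)|,|a_k(x)|\le ka_1(x)$. Hence
$$\mu_0(H_m\phi)\ge\frac{a_1(x)}{L}e^{-\beta t}\int\varphi_1\phi,\qquad
\Big|\frac{\mu_0^f(H_m\phi)}{\mu_0(H_m\phi)}-\theta\Big|\le4\Psi(x,f)e^{-3\beta t}+Ce^{-8\beta t}.$$

Let $r:=\lceil\log L\rceil$ and $m_i:=(K-1)\tau+i\lfloor\tau/r\rfloor$ for $1\le i\le r$. Take for $\phi$ the indicator of $[-L/r,0]$ or of $[-L,-L+L/r]$. Then $\mu_0(H_{m_i}\phi)\ge c_KL^{-1/10}r^{-2}$. By Proposition~\ref{p:heat}, w.h.p.\ all the $\mu^f_{m_i}(\phi)$ and $\mu_{m_i}(\phi)$ are within $L^{-1/2}$ of their approximations. Their ratios are averages of the non-decreasing vectors $f_{m_i}$. So w.h.p., for all $i$ and $j$,
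\begin{equation}\label{e:layer}
\begin{aligned}
f_{m_i}(j)&\le\theta+\epsilon&&\text{if }X_{m_i}(j)<-L/r,\\
f_{m_i}(j)&\ge\theta-\epsilon&&\text{if }X_{m_i}(j)>-L+L/r,
\end{aligned}
\end{equation}
where $\epsilon:=4\Psi(x,f)e^{-3\beta(K-1)}+Ce^{-8\beta(K-1)}+o(1)$. Let $\mathcal E\in\U$ be the event that~\eqref{e:layer} holds and that all the $\Pi_{m_i}$ belong to $\T$. It holds w.h.p.\ by Lemma~\ref{l:typ}.

Put $m:=m_r$. Call a particle of $X_m$ \emph{high} if its ancestors at all the times $m_i$ lie in $[-L/r,h]$, and \emph{low} if they all lie in $[-L-33h,-L+L/r]$. These intervals have length at most $2L/r$, while $S$ has increments of variance at least $cL^2/r$ between the times $m_i$. By the many-to-one formula, the expected weight of the high and low particles is at most $2(C/\sqrt r)^r$. This is smaller than any power of $1/L$. On $\mathcal E$, the rightmost particle has weight at least $e^{-2h-1}$, and every particle has weight at least $e^{-33h}/N$. Therefore
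\begin{equation}\label{e:trap}
\P(\mathcal E,\ X_m(N)\text{ is high})=o(1),\qquad\frac1N\sum_j\P(\mathcal E,\ X_m(j)\text{ is low})=o(1).
\end{equation}

Given $\U$, follow an ancestral line backwards from time $m$. The values of the vectors $f_n$ along it form a martingale. Stop it at the first time $m_i$ at which the relevant line of~\eqref{e:layer} applies. On $\mathcal E$ this gives
$$f_m(N)\le\theta+\epsilon+\P(X_m(N)\text{ is high}\mid\U),\qquad f_m(j)\ge\theta-\epsilon-\P(X_m(j)\text{ is low}\mid\U).$$
To control the leftmost particle we take one more step. The $N$ discarded children have $\tilde f_{m+1}(j)\le f_{m+1}(1)$, and each parent has two children. By Jensen's inequality,
$$N\big(\theta-\epsilon-f_{m+1}(1)\big)^+\le\sum_{j\le2N}\big(\theta-\epsilon-\tilde f_{m+1}(j)\big)^+\le2\sum_{j\le N}\big(\theta-\epsilon-f_m(j)\big)^+ .$$
Since also $f_{m+1}(N)\le f_m(N)$, we get $\E\osc f_{m+1}\le2\epsilon+o(1)$ from~\eqref{e:trap}. Finally $m+1\le n_K$, and $\osc f_n$ is non-increasing in $n$.
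\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Use the strong Markov property at the first time when the population is spread. Lemma~\ref{l:burn} and Proposition~\ref{p:osc} give $q(\tau+n_K)\le3De^{-3\beta K}$ for fixed $K$ and large $N$. By submultiplicativity and Proposition~\ref{p:contr}(c),
$$\liminf_NL^2\lambda_N\ge\frac{3\beta K-\log(3D)}{K+1},$$
and the right-hand side tends to $3\beta$ as $K\to\infty$. We also record that, for large $N$,
\begin{equation}\label{e:q}
q(n)\le Ce^{-\beta n/L^2}\qquad\text{for all }n\ge0 .
\end{equation}

For the converse, let $\epsilon_0:=1/(2D)$. Let $\G$ be the set of pairs $(x,J)$ such that $x$ is spread and $\Psi(x,e_J)\ge\epsilon_0$. For non-decreasing $f$, put
$$\ell(x,f):=\sum_{J:(x,J)\in\G}\big(f(J+1)-f(J)\big).$$
If $x$ is spread, expanding $f$ over the $e_J$ gives $\ell(x,f)\ge\Psi(x,f)-\epsilon_0\osc f$.

Let $(x,J)\in\G$ with $x$ normalized, and let $f=e_J$ and $n=n_K$. By Proposition~\ref{p:heat}, $\E[Z(X_n);\Omega_0]\le Ca_1(x)$, so $Z(X_n)\le a_1(x)\log L$ w.h.p. Corollary~\ref{c:modes} then shows that w.h.p.\ $X_n$ is spread and $\Psi(X_n,f_n)=e^{-3\beta K}\Psi(x,f)+o(1)$. With Proposition~\ref{p:osc}, we obtain
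$$\E_x\ell(X_n,f_n)\ge\tfrac12e^{-3\beta K}\Psi(x,f)-\tfrac12e^{-8\beta K}-o(1)\ge\tfrac14\epsilon_0e^{-3\beta K}=:\varrho,$$
provided that $K$, and then $N$, are large. Lemma~\ref{l:mono}, linearity and the Markov property give
$$\E_x\osc f_{mn}\ge\E_x\ell(X_{mn},f_{mn})\ge\varrho^m\qquad\text{for all }m\ge1 .$$

Let $x$ have $\lfloor N^{1/4}\rfloor$ particles at $-L/4$, $\lfloor N^{3/4}\rfloor$ particles at $-3L/4$, and the others at $-2L$. Let $e_J$ mark the first group. For $0\le t\le1$,
$$a_1(x+te_J)=2^{-1/2}+o(1),\qquad\Psi(x+te_J,e_J)=\frac{2\sqrt2\,e^t}{(1+e^t)^2}+o(1)>\frac12 .$$
So $(x+te_J,J)\in\G$. Integrate Proposition~\ref{p:contr}(a) along this segment, with $F=\diam$, and use Lemma~\ref{l:BG}(b):
$$\varrho^m\le\E_{x+e_J}\diam X_{mn}-\E_x\diam X_{mn}\le CL^{3/2}d_N(mn-n_0).$$
Letting $m\to\infty$, we find $\limsup_NL^2\lambda_N\le3\beta+K^{-1}\log(4/\epsilon_0)$. Now let $K\to\infty$.
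\end{proof}

\section{The lower bound}\label{s:lower}

\begin{proof}[Proof of the first part of Theorem~\ref{t:mix}]
Let $x^+$ have $\lfloor N^{1/4}\rfloor$ particles at $-L/4$, and let $x^-$ have $\lfloor N^{3/4}\rfloor$ particles at $-3L/4$. In both cases the other particles are at $-2L$. Then $a_2(x^\pm)=\pm1+o(1)$. Take $n:=\lfloor L^2\log L/(5\beta)\rfloor$. By Corollary~\ref{c:modes}, starting from $\hat x^\pm$ we have w.h.p.
$$Z(X_n)\,a_2(X_n)=(\pm1+o(1))L^{-4/5}+O(L^{-9/10}).$$
The sign of $a_2(X_n)$ is a function of the shape, and w.h.p.\ it reveals the initial condition. Hence $d_N(n)\to1$.
\end{proof}

\section{The upper bound}\label{s:upper}

By~\eqref{e:q}, two populations can be brought within any power of $1/L$ of each other in time $O(L^2\log L)$. The next proposition shows that this is enough, although it is far from the distance $N^{-1/2}$ that a one-step coupling would require.

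\begin{prop}\label{p:feller}
There are constants $K_0$ and $\alpha$ with the following property. If $x$ is normalized and spread, $\|x-x'\|_\infty\le L^{-\alpha}$ and $n=\lfloor K_0L^2\log L\rfloor$, then $\|P^n(x,\cdot)-P^n(x',\cdot)\|_{TV}=o(1)$.
\end{prop}

\begin{proof}[Proof of the second part of Theorem~\ref{t:mix}]
Start from any two populations. By Proposition~\ref{p:contr}(b) and~\eqref{e:q}, we can couple them so that, after $CL^2\log L$ generations and a translation of one of them, $\|X-X'\|_\infty\le L^{-\alpha}$ w.h.p. Continue with the coupling of Lemma~\ref{l:BG}(a), which does not increase this distance, until $X$ is spread. By Lemma~\ref{l:burn}, this takes at most $\tau$ generations w.h.p. Translate both populations so that $X$ is normalized, and apply Proposition~\ref{p:feller}.
\end{proof}

\subsection{Two lemmas}

The first lemma says that a particle with many neighbors has little influence on a symmetric function.

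\begin{lemma}\label{l:crowd}
Let $\Theta$ be a bounded symmetric function on $\R^{k+1}$, $k\ge0$. Let $z_0,\dots,z_k$ be independent, with densities $p(\cdot-y_i)$, where $|y_i-y_0|\le2$. Then
$$|\partial_{y_0}\E\Theta(z_0,\dots,z_k)|\le C\|\Theta\|_\infty/\sqrt{k+1}.$$
\end{lemma}

\begin{proof}
Write $\inf_{|y-y_0|\le2}p(\cdot-y)=c_0\bar p$, where $\bar p$ is a probability density. Since $\bar p(z)\ge c\,p(z-y_0)e^{-C|z-y_0|}$, the function $\eta:=-p'(\cdot-y_0)/\bar p$ has mean zero and finite variance under $\bar p$. The derivative equals $\E[\Theta\,\eta(z_0)]$, where $z_0$ now has density $\bar p$.

Each $z_i$ with $i\ge1$ can be drawn from $\bar p$ with probability $c_0$, and from another law otherwise. Condition on the set $A$ of indices of the first kind. By symmetry, $\eta(z_0)$ may be replaced by the average of $\eta(z_i)$ over $A\cup\{0\}$. This average has $L^2$ norm $C(|A|+1)^{-1/2}$. We conclude using $\E(|A|+1)^{-1}\le1/(c_0(k+1))$.
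\end{proof}

The second lemma is deterministic. A bounded approximate solution of the backward heat equation which is tiny on a half-line must be small up to a distance $L$ from it.

\begin{lemma}\label{l:uc}
There is a numerical constant $D_1\ge100$, independent of $K_0$, such that the following holds for large $L$. Let $100\log L\le M\le2L$, $s:=\lceil D_1L^2/M\rceil$ and $y_*\in[-L,0]$. Let $W_0,\dots,W_s$ be measurable functions with
$$|W_j|\le1\text{ on }\R,\quad|W_j|\le e^{-M/4}\text{ on }[0,\infty),\quad|W_j-\TT W_{j+1}|\le e^{-M/4}\text{ on }[y_*,\infty).$$
Then $|W_0(y)|\le1/4$ for all $y\ge y_*+D_1\sqrt s$.
\end{lemma}

\begin{proof}
\emph{A test function.} Let $\psi$ be the Gaussian density with mean $s/2$ and standard deviation $\delta:=s/\sqrt M$. Note that $\delta\to\infty$, $\delta=o(s)$ and $s=o(L^2)$. Define
$$u(t,z):=\sum_{k\ge0}\frac{z^{2k+1}}{(2k+1)!}\Big(\frac2{\sigma^2}\Big)^k\psi^{(k)}(t).$$
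On a complex disc of radius $s/8$ centered at a real $t$, we have $|\psi|\le e^{M/128}$, and $|\psi|\le e^{-M/16}$ if $t\in\{0,s\}$. Cauchy's estimates and the inequality $k!/(2k+1)!\le1/k!$ bound $|u(t,z)|$ by $|z|e^{12z^2/s}$ times these quantities. Taking $D_1\ge14000$, we get, for $|z|\le3L$,
\begin{equation}\label{e:u1}
|u(t,z)|\le3Le^{M/64},\qquad|u(0,z)|,\ |u(s,z)|\le3Le^{-M/20}.
\end{equation}
Discs of radius $\delta$ give in the same way
\begin{equation}\label{e:u2}
|u(j,z)-z\psi(j)|\le|z|\big(e^{2z^2/\delta}-1\big)\psi^*(j),\qquad\text{with }\sum_j\psi^*(j)\le C,
\end{equation}
where $\psi^*(j)$ is the maximum of $|\psi|$ on the disc centered at $j$. Moreover $\partial_tu=\frac{\sigma^2}2\partial_z^2u$. In view of the growth bound, $\TT u(t,\cdot)=u(t+1,\cdot)$.

\emph{A time average of $W$ is small.} Fix $y_0\in[y_*,L/2]$. Put $v_j:=u(j,\cdot-y_0)$ and $u_j:=v_j\un_{[y_0,L)}$. Since $\TT$ is self-adjoint,
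$$\sum_{j=0}^{s-1}\int(\TT u_j-u_{j+1})W_{j+1}=\sum_{j=0}^{s-1}\int u_j(\TT W_{j+1}-W_j)+\int u_0W_0-\int u_sW_s .$$
The right-hand side is $o(1)$ by~\eqref{e:u1}. On the left, $\TT u_j-u_{j+1}=[v_j]_{y_0}-[v_j]_L$, where
$$[v]_a:=\TT(v\un_{[a,\infty)})-\un_{[a,\infty)}\TT v .$$
Only steps that cross $a$ contribute to $[v]_a$, so
$$\|[v]_a\|_1\le\int|v(y)|\,\P(\zeta\ge|y-a|)\,dy .$$
Thus $[v_j]_L$ has $L^1$ norm at most $CLe^{M/64}$, of which at most $e^{-cL^2}$ lies in $(-\infty,0)$. Its total contribution is $o(1)$. By~\eqref{e:u2}, replacing $v_j$ by $\psi(j)(\cdot-y_0)$ in $[v_j]_{y_0}$ costs $O(1/\delta)$ in total. For the linear function,
$$[\,\cdot-y_0]_{y_0}(y)=\E(\zeta-|y-y_0|)^+=:\tfrac{\sigma^2}{2}\kappa(y-y_0),$$
and $\kappa$ is an even probability density. We have proved that
$$\overline W:=\sum_{j=0}^{s-1}\psi(j)\,\kappa*W_{j+1}=o(1)\qquad\text{uniformly on }[y_*,L/2].$$

\emph{Back to time $0$.} For $y\ge0$ there is nothing to prove, so let $y_*+D_1\sqrt s\le y<0$. By Kolmogorov's inequality, the walk $(S_j)_{j\le s}$ started at $y$ goes below $y_*$ with probability at most $\sigma^2/D_1^2$. Stopping it there gives
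$$|W_0(y)-\TT^jW_j(y)|\le se^{-M/4}+2\sigma^2/D_1^2\qquad(j\le s).$$
The weights $\psi(j)$ have total mass $1+o(1)$ and concentrate on $j=(1+o(1))s/2$. For such $j$, the kernels of $\TT^{j+1}$ and of $\TT^{\lfloor s/2\rfloor}(\kappa*\cdot)$ differ by $o(1)$ in $L^1$. Hence
$$|W_0(y)|\le|\TT^{\lfloor s/2\rfloor}\overline W(y)|+2\sigma^2/D_1^2+o(1)\le3\sigma^2/D_1^2+o(1).\qedhere$$
\end{proof}

\subsection{Proof of Proposition~\ref{p:feller}}

\subsubsection{Localization}

Equip $[-\infty,\infty)^{2N}$ with the distance $\sum_i|e^{\Pi(i)}-e^{\Pi'(i)}|$, and let
$$\omega(\Pi):=\big(1-e^{35h}\operatorname{dist}(\Pi,\T)\big)^+ .$$
This function is symmetric, equals $1$ on $\T$, and satisfies $|\partial_i\omega|\le e^{35h}e^{\Pi(i)}$. Put $\ell_-:=-L-34h$ and $\ell_+:=-L+3h$. Moving a point from $y$ by one unit or more costs at least $e^y/2$ in our distance. So (T1)--(T3) show that, if $\omega(\Pi)>0$:
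\begin{itemize}
\item[(i)] fewer than $N/2$ points lie above $\ell_+-2$;
\item[(ii)] more than $N$ points lie above $\ell_-$;
\item[(iii)] for each $y\in[\ell_+,-3h]$, at least $\frac12e^{-y-h}$ points lie within distance $2$ of $y$.
\end{itemize}
In particular, points above $\ell_+-2$ are selected, and points below $\ell_-$ are not.

Fix a measurable function $F$ of the population, with $0\le F\le1$. Define $F_n:=F$ and, going backwards in time,
$$\Theta_m(\Pi):=\omega(\Pi)F_m(\sel\Pi),\qquad F_{m-1}(x):=\E_x\Theta_m(\Pi_1).$$
For $m<n$, $F_m$ is smooth and its partial derivatives are bounded by $2\|p'\|_1$. For $x\in\R^{N-1}$ and $y\in\R$, set
$$w_m(x,y):=e^{-y}\partial_yF_m(x,y),\qquad\bar w_m(y):=\sup_x|w_m(x,y)|,\qquad\mathcal M_m:=\sup_y\bar w_m(y).$$
Thus
\begin{equation}\label{e:obs}
\bar w_m(y)\le Ce^{-y},\qquad|\partial_i\Theta_m(\Pi)|\le(\mathcal M_m+e^{35h})e^{\Pi(i)} .
\end{equation}
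Our goal is to show that $\mathcal M_{2\tau}\le L^C$.

\subsubsection{The recursion}

Let $\Pi$ be the list of the $2N-2$ children of $x$. Differentiate with respect to the two children of $y$, and use~\eqref{e:tilt}. For $m\le n-2$ this gives
\begin{equation}\label{e:rec}
w_m(x,y)=\E\big[\omega(\Pi,y_1,y_2)\,\un(y_1\text{ is selected})\,w_{m+1}(x',y_1)\big]+O(e^{35h}).
\end{equation}
Here $y_1=y+\zeta$ and $y_2=y+\xi$ are independent of each other and of $\Pi$, and $x'$ consists of the $N-1$ largest points of $(\Pi,y_2)$. The error term comes from the derivative of $\omega$. By (ii),
\begin{equation}\label{e:max}
\bar w_m(y)\le\E\big[\bar w_{m+1}(y+\zeta);\,y+\zeta\ge\ell_-\big]+O(e^{35h}).
\end{equation}
With~\eqref{e:obs}, this shows that $\mathcal M_m\le L^CN$ for all $m\le n-2$. The main step is the following.

\medskip
\noindent{\bf Claim.} \emph{There are a numerical constant $D_2$, independent of $K_0$, and a constant $C_1$ with the following property. Let $C_1\log L\le M\le2L$ and $m'\le n-2$. If $\mathcal M_m\le e^M$ for all $m\le m'$, then $\mathcal M_m\le e^{M-1}$ for all $m\le m'-D_2L^2/M$.}
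\medskip

Let $s$ be as in Lemma~\ref{l:uc}, and $y_*:=-L+\sqrt s$. We take $D_2$ large enough that all the time indices below are at most $m'$.

\subsubsection{Away from the left end}

Let $x''$ consist of the $N-1$ largest points of $\Pi$, and let $\omega'':=\omega(\Pi,-\infty,-\infty)$. These do not depend on $y$. We compare the integrand in~\eqref{e:rec} with $\omega''w_{m+1}(x'',y_1)$.

Suppose that $y_1\ge\ell_+$. By (i), the indicator in~\eqref{e:rec} can then be dropped. Next,
$$|\omega(\Pi,y_1,y_2)-\omega''|\le e^{35h}(e^{y_1}+e^{y_2}).$$
Finally, $x'$ is either equal to $x''$, or obtained from it by moving its lowest particle up to $y_2$. Couple the steps $\xi',\xi''$ of the two children of that particle in the two populations. By~\eqref{e:obs}, the move changes $\Theta_{m+2}$ by at most $2e^Me^{y_2}(e^{\xi'}+e^{\xi''})$, and the change is a symmetric function of the other children.

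If $\omega''>0$, then by (i) and (iii) the populations $x'$ and $x''$ share $k$ particles within distance $2$ of $y_1$, where $k+1\ge\frac12e^{-y_1-3h}$. (For $y_1>-3h$ this holds with $k=0$.) Apply Lemma~\ref{l:crowd} to a child of $y_1$ and to one child of each of these particles, conditionally on the rest. Doing so for both children of $y_1$, we get
$$|w_{m+1}(x',y_1)-w_{m+1}(x'',y_1)|\le L^Ce^Me^{y_2-y_1/2}.$$

Taking expectations, we find, for $y\le0$,
$$\big|w_m(x,y)-\E[\omega''w_{m+1}(x'',y+\zeta)]\big|\le L^C\big(1+e^{M+y/2}\big)+2e^M\P(y+\zeta<\ell_+).$$
Since $s\ge25M$ and $h=o(\sqrt s)$, the last term is at most $2$ when $y\ge y_*$. By~\eqref{e:obs}, the left-hand side is also at most $Ce^{-y}$, for all $y$. Use the first bound for $y\le-2M/3$ and the second otherwise. If $C_1$ is large, we obtain
\begin{equation}\label{e:defect}
\big|w_m(x,y)-\E[\omega''w_{m+1}(x'',y+\zeta)]\big|\le L^Ce^{2M/3}\le e^{3M/4}\qquad(y\ge y_*).
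\end{equation}

The map $x\mapsto x''$ is one generation of the system with $N-1$ particles. Run this system from $x$. Call $x''_j$ its state after $j$ generations, and $\omega''_j$ the corresponding factor. Define
$$W_j(y):=e^{-M}\,\E\big[\omega''_1\cdots\omega''_j\,w_{m+j}(x''_j,y)\big],\qquad0\le j\le s .$$
By~\eqref{e:obs} and~\eqref{e:defect}, these functions satisfy the assumptions of Lemma~\ref{l:uc}. Since $x$ is arbitrary,
$$\bar w_m(y)\le e^M/4\qquad\text{for }y\ge-L+(D_1+1)\sqrt s .$$

\subsubsection{Near the left end}

Now let $y<-L+(D_1+1)\sqrt s$. Iterating~\eqref{e:max} $s'$ times gives
$$\bar w_m(y)\le e^M\,\P_y(S_1,\dots,S_{s'}\ge\ell_-)+O(s'e^{35h}).$$
Except with probability $o(1)$, the event in question implies that $S$ stays above $\ell_--h$ during $[1,s']$. Recall that $h=o(\sqrt s)$. By the reflection principle, its probability is at most $1/4$ when $s'=D_3s$, for an integer $D_3$ depending only on $D_1$. If $C_1$ is large, we get $\bar w_m(y)\le e^{M-1}$. This proves the Claim, with $D_2:=2D_1D_3$.

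\subsubsection{Conclusion}

Apply the Claim with $M=\lfloor2L\rfloor,\lfloor2L\rfloor-1,\dots,\lceil C_1\log L\rceil$ in turn, starting from $m'=n-2$. The number of generations used is at most
$$\sum_{M\le2L}\big(D_2L^2/M+1\big)\le2D_2L^2\log L .$$
We choose $K_0:=3D_2$, which is legitimate since $D_2$ does not depend on $K_0$. Then $\mathcal M_{2\tau}\le L^C$. By~\eqref{e:obs}, both $\Theta_{2\tau}$ and $\omega$ are $L^C$-Lipschitz for our distance.

Let $x,x'$ be as in the proposition, and couple the two systems as in Lemma~\ref{l:BG}(a). The distance between $\Pi_m$ and $\Pi'_m$ is at most $2L^{-\alpha}Z(\Pi_m)$, whose mean is at most $2L^{-\alpha}$. For $\alpha$ large, it follows that
$$\E|\Theta_{2\tau}(\Pi_{2\tau})-\Theta_{2\tau}(\Pi'_{2\tau})|=o(1),\qquad\sum_{m=2\tau}^n\E|\omega(\Pi_m)-\omega(\Pi'_m)|=o(1).$$
On the other hand,
$$\E\,\Theta_{2\tau}(\Pi_{2\tau})=\E\Big[F(X_n)\prod_{m=2\tau}^n\omega(\Pi_m)\Big],$$
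and likewise for the second system. By Lemma~\ref{l:typ}, the product equals $1$ w.h.p.\ for the first system. It therefore has mean $1-o(1)$ for the second. Hence $|P^nF(x)-P^nF(x')|=o(1)$, uniformly in $F$. \qed

\section{Discussion}\label{s:disc}

The remarks of this section are not proved.

The weight of the population follows the heat equation in an interval of length $L$, with eigenvalues $\beta k^2/L^2$. The first eigenvalue is the velocity shift, in the units of Section~\ref{s:not}. The difference between the first two is $\lambda_N$, since the shape only sees ratios of modes. Ancestral lines exchange their order on the time scale $L^2$, long before they merge. This is enough for the positions to forget the past while the genealogy still remembers it.

The factor $\log\log N$ should reflect the size of the equilibrium fluctuations. During $L^2$ generations, the leading particles are expected to perturb the low modes by a relative amount of order $1/L$. An initial perturbation is drowned in this noise after a time $\lambda_N^{-1}\log L$. We therefore conjecture that the chain has a cutoff at time
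$$\frac{(\log N)^2\log\log N}{3\pi^2\log2}.$$
Our lower bound is $3/5$ of this value. Our upper bound has the right order, but its constant is far larger.

We have treated Gaussian steps only. Lemma~\ref{l:mono} needs no more than a log-concave density. For such steps, under the assumptions of~\cite{BG}, we expect Theorem~\ref{t:mix} and the relation $\lambda_N\sim3t^*(v_\infty-v_N)$ to remain valid. Some smoothness is needed in general. With Bernoulli steps and generic real initial positions, the fractional part of a position identifies its ancestor, so that mixing has to wait for the genealogy.

\end{document}
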